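\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tC}{\widetilde{C}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}

\begin{document}

\title[Algebraic points of large degree]{Northcott's theorem and the number of algebraic points of large degree on an arbitrary variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


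\begin{abstract}
We count algebraic points of fixed degree and bounded height on an arbitrary quasi-projective variety $X$ over a number field.
For every sufficiently large degree which occurs on $X$, we prove an asymptotic formula.
Its exponent is determined by the degree and the Euler characteristic of certain curves of minimal degree on $X$, and almost all the points lie on these curves.
No hypothesis is made on the geometry of $X$ or on its rational points.
This settles in large degree, for all varieties, a counting problem which W.\ M.\ Schmidt studied for projective space.
The proof rests on an upper bound for points lying on no curve of small degree, and on a bound of the correct order for points on a curve which decays rapidly with the height of the curve.
\end{abstract}

\maketitle

\section{Introduction}

By Northcott's theorem~\cite{Nor49}, a projective variety has only finitely many algebraic points of bounded degree and bounded height.
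Our purpose is to find out how many there are.
Let $k$ be a number field of degree $\kappa$ and let $H$ be the absolute multiplicative Weil height on $\PP^n(\overline{k})$.
The model for all results of this kind is Schanuel's count of rational points.

\begin{theorem}[\cite{Sch79}]\label{thmschanuel}
There is a constant $c = c(k,n) > 0$ such that
\[
\#\{\alpha \in \PP^n(k) : H(\alpha) \leq T\} \sim c\, T^{\kappa(n+1)} \ \text{as} \ T \to \infty.
\]
\end{theorem}

In~\cite{Sch93}, W.\ M.\ Schmidt took up the problem in which the degree of the point is fixed but its field of definition varies.
For $X \subseteq \PP^n_k$ and $d \geq 1$, put
\[
Z_d(X,T) := \#\{\alpha \in X(\overline{k}) : [k(\alpha):k] = d, \ H(\alpha) \leq T\}.
\]

\begin{theorem}[\cite{Sch93}]\label{thmschmidt}
For fixed $k$, $n$, $d$ and all large $T$,
\[
T^{\kappa d(\max(n,d)+1)} \ll Z_d(\PP^n,T) \ll T^{\kappa d(d+n)}.
\]
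\end{theorem}

Asymptotic formulas for $Z_d(\PP^n,T)$ have since been found for $n = 1$, for $d = 2$, and for $n$ large compared with $d$.
For other varieties the case $d = 1$ is already the subject of the conjectures of Batyrev and Manin~\cite{BM90} and of Bombieri and Lang, and a general answer is out of reach.

We show that the problem has a complete answer, for every variety, once $d$ is large.
The points of degree $d$ then accumulate on curves of bounded degree, and their number is asymptotic to the sum of the contributions of those curves.
There may be infinitely many such curves, of positive genus, and their union may be Zariski dense.
Most of the work therefore goes into a bound which is uniform in the curve and allows the contributions to be added up.

\section{Main results}

A \emph{variety} is a reduced locally closed subscheme of a projective space over $k$.
It need not be irreducible or smooth.
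We work in $\PP^n_k$, and we may assume that $n \geq 2$.
Write $h := \log H$.
For a number field $F$, write $H_F := H^{[F:\QQ]}$, and let $\cO_F$ and $\Delta_F$ be its ring of integers and the absolute value of its discriminant.

It is convenient to count closed points, that is, Galois orbits.
For a closed point $x$ of degree $d = [k(x):k]$ let $M(x) := H(x)^{\kappa d}$, and define
\[
N_d(X,B) := \#\{x \in X \ \text{closed} : [k(x):k] = d, \ M(x) \leq B\}.
\]
Thus $Z_d(X,T) = d\, N_d(X,T^{\kappa d})$.

A \emph{curve} is an integral closed subscheme $C \subseteq \PP^n_k$ of dimension one.
It need not be geometrically irreducible.
Its normalization $\tC$ is a smooth geometrically connected curve over the number field $F = H^0(\tC,\cO_{\tC})$.
Let $g$ be the genus of $\tC$ over $F$ and let $f := [F:k]$.
Then $C$ has $f$ geometric components, each of degree $(\deg C)/f$.
Define
\[
\chi(C) := f(1-g), \qquad \iota(C) := \gcd\{[k(x):k] : x \in \tC \ \text{closed}\}, \qquad a_d(C) := \frac{d+\chi(C)}{\deg C}.
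\]
Note that $f$ divides $\iota(C)$, and that $\iota(C)$ divides $\deg C$.
Projecting to a plane shows that $-(\deg C)^2 \leq \chi(C) \leq \deg C$, so that
\begin{equation}\label{eqabounds}
\frac{d}{\deg C} - \deg C \leq a_d(C) \leq \frac{d}{\deg C} + 1.
\end{equation}
We call $C$ a \emph{curve of $X$} if $C \cap X$ is dense in $C$.
A curve of $X$ is \emph{$d$-admissible} if $\iota(C)$ divides $d$.

\subsection{The asymptotic formula}

\begin{theorem}\label{thmmain}
Let $X \subseteq \PP^n_k$ be a variety.
There is a $d_0$ such that the following holds for every $d \geq d_0$ for which $X$ has a closed point of degree $d$.

The variety $X$ has $d$-admissible curves.
Let $e$ be the least degree of such a curve, and let $\chi$ be the largest value of $\chi(C)$ among those of degree $e$.
Then there is a constant $0 < c_d(X) < \infty$ such that
\[
N_d(X,B) \sim c_d(X)\, B^{(d+\chi)/e} \ \text{as} \ B \to \infty.
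\]
All but $o(B^{(d+\chi)/e})$ of these points lie on $d$-admissible curves $C$ with $\deg C = e$ and $\chi(C) = \chi$.
The pair $(e,\chi)$ depends only on the residue class of $d$ modulo a fixed integer.
\end{theorem}

In particular, no power of $\log B$ ever occurs.
Here are two cases in which the exponent is easy to find.

\begin{corollary}\label{corexamples}
For all sufficiently large $d$, the following hold with positive constants $c$.
\begin{enumerate}
\item If $X$ contains a line defined over $k$, for instance if $X$ is a projective space or a Grassmannian of positive dimension in its Pl\"ucker embedding, then $Z_d(X,T) \sim c\, T^{\kappa d(d+1)}$.
\item Let $X$ be the Jacobian of a smooth projective curve of genus $g \geq 1$ with a $k$-rational point.
Suppose that $X$ is geometrically simple and is embedded by a line bundle algebraically equivalent to $m\Theta$, where $\Theta$ is the theta divisor.
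Then $Z_d(X,T) \sim c\, T^{\kappa d(d+1-g)/(mg)}$.
\end{enumerate}
\end{corollary}

Let us compare Theorem~\ref{thmmain} with earlier work.
For $X = \PP^n$ and $k = \QQ$, Schmidt~\cite{Sch95} obtained asymptotic formulas for $d = 2$, and Gao~\cite{Gao95} treated the range $n > d > 2$.
Masser and Vaaler~\cite{MV07} solved the problem for $\PP^1$, for all $k$ and $d$.
Widmer~\cite{Wid09} solved it over any $k$ for $n$ larger than about $5d/2$, and Guignard~\cite{Gui17} enlarged this range.
The last two results need $n$ to exceed $d$, which is opposite to our range.
Points of small degree on some Fano varieties have been studied through Manin's conjecture for Hilbert schemes of points, starting with Le Rudulier~\cite{LeR14}.
We know of no published asymptotic formula which is valid for all large $d$ on a variety of dimension at least two.

\subsection{Points on and off curves of small degree}

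Theorem~\ref{thmmain} will be deduced from two estimates which make no reference to $X$.
The first says that few points avoid all curves of small degree.

\begin{theorem}\label{thmoff}
Let $d, E \geq 1$ be integers and let $B \geq 1$.
The number of closed points $x \in \PP^n_k$ of degree $d$ with $M(x) \leq B$ which lie on no curve of degree at most $E$ is $O_{k,n,d,E}(B^{\beta})$, where
\[
\beta = \frac{4\kappa d}{E} + 2E + 2(n-1)\big\lceil 2\sqrt{\kappa d}\,\big\rceil.
\]
\end{theorem}

To state the second we need a height on curves.
Fix $E$, and let $Y$ be the locus of geometrically integral curves of degree at most $E$ in the Hilbert scheme of $\PP^n_k$, with its reduced structure.
The arithmetic genus of such curves is bounded, so $Y$ is quasi-projective.
We fix a projective embedding of $Y$.
The geometric components of a curve $C$ of degree at most $E$ form a closed point $y \in Y$, whose residue field is the field $F$ introduced above.
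We put
\[
H(C) := 2H(y).
\]

\begin{theorem}\label{thmon}
There are $\theta > 0$ and $d_1$, depending only on $k$, $n$ and $E$, such that the following hold for every $d \geq d_1$ and every curve $C \subseteq \PP^n_k$ of degree at most $E$.
\begin{enumerate}
\item For all $B \geq 1$, with an implied constant independent of $C$ and $B$,
\[
N_d(C,B) \ll H(C)^{-\theta d^2} B^{a_d(C)}.
\]
\item The limit $c_d(C) := \lim_{B \to \infty} B^{-a_d(C)} N_d(C,B)$ exists.
It is positive if and only if $\iota(C)$ divides $d$.
If $\iota(C)$ does not divide $d$, then $N_d(C,B) = 0$.
\end{enumerate}
\end{theorem}

The constant $c_d(X)$ is the sum of $c_d(C)$ over the curves singled out in Theorem~\ref{thmmain}.

Several of our tools are borrowed.
In the proof of Theorem~\ref{thmoff} we describe a point by equations with small coefficients, which is the device Couveignes~\cite{Cou20} used to enumerate number fields.
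Regarding points of degree $d$ as the irreducible members of a linear system extends the treatment of $\PP^1$ in~\cite{MV07}.
The covering in Lemma~\ref{lemcover} is in the tradition of work on Thue equations and decomposable form inequalities~\cite{BS87, Thu01}.
The rank bound in Lemma~\ref{lemclasses} is of the kind proved by Ooe and Top~\cite{OT89}.

\section{Proof of Theorem~\ref{thmoff}}

We use a form of Siegel's lemma in which the discriminant of the field does not appear.

\begin{theorem}[Bombieri and Vaaler; see {\cite[Theorem 2.9.19]{BG06}}]\label{thmsiegel}
Let $K$ be a number field of degree $D$, let $s > D$, and let $\xi \in K^s$ be nonzero, with projective height $H(\xi)$.
There is a nonzero $u \in \ZZ^s$ such that
\[
\sum_{i=1}^s u_i \xi_i = 0 \quad \text{and} \quad \max_i |u_i| \leq \big(\sqrt{s}\, H(\xi)\big)^{D/(s-D)}.
\]
\end{theorem}

Put
\[
s := 2\kappa d, \qquad t_1 := E + \lfloor 2\kappa d/E \rfloor, \qquad t_r := \big\lceil 2\sqrt{\kappa d}\,\big\rceil \quad (2 \leq r \leq n).
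\]

\begin{lemma}\label{lemhilbert}
Let $V \subseteq \PP^n_k$ be an integral closed subscheme of dimension $r \geq 1$.
If $r = 1$, suppose that $\deg V \geq E$.
Then there are $s$ monomials of degree $t_r$ which are linearly independent in the homogeneous coordinate ring of $V$.
\end{lemma}
\begin{proof}
Let $\eta_V$ be the Hilbert function of $V$.
We have to show that $\eta_V(t_r) \geq s$.
If $r \geq 2$, then three of the coordinates are algebraically independent in the coordinate ring, so $\eta_V(t_r) \geq t_r^2/2 \geq s$.

If $r = 1$, a general hyperplane section of $V$ consists of at least $E$ distinct geometric points.
These impose at least $\min(j+1,E)$ independent conditions on forms of degree $j$.
Hence $\eta_V(j) - \eta_V(j-1) \geq \min(j+1,E)$ for $j \geq 0$, and so $\eta_V(t_1) \geq (t_1-E+2)E \geq s$.
\end{proof}

Fix such a set of monomials for each $V$.
Let $x$ be one of the points to be counted.
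We construct a chain
\[
\PP^n_k = V_n \supset V_{n-1} \supset \dots \supset V_0 = \{x\}
\]
of integral closed subschemes with $\dim V_r = r$.
Suppose that $V_r \ni x$ has been found and that $r \geq 1$.
If $r = 1$, then $\deg V_1 > E$ by the hypothesis on $x$.
So Lemma~\ref{lemhilbert} applies in all cases.

Let $\xi \in k(x)^s$ be the vector of values at $x$ of the monomials attached to $V_r$.
Either $\xi = 0$ or $H(\xi) \leq H(x)^{t_r}$.
In both cases, by Theorem~\ref{thmsiegel} with $D = \kappa d$, some nontrivial integer combination $G_r$ of these monomials vanishes at $x$ and has coefficients of absolute value at most $\sqrt{s}\, B^{t_r/(\kappa d)}$.
The form $G_r$ does not vanish identically on $V_r$.
Let $V_{r-1}$ be an irreducible component of $V_r \cap \{G_r = 0\}$ containing $x$.

Given $V_r$, the number of possibilities for $G_r$ is
\[
\ll B^{s t_r/(\kappa d)} = B^{2t_r}.
\]
Given $V_r$ and $G_r$, B\'ezout's theorem leaves at most $t_r t_{r+1} \cdots t_n$ possibilities for $V_{r-1}$.
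So the number of chains, and hence of points $x$, is $\ll B^{2(t_1+\dots+t_n)} \leq B^{\beta}$.
This proves Theorem~\ref{thmoff}.

\section{Proof of Theorem~\ref{thmon}}

It is essential to keep track of which exponents depend on $d$.
In this section the letter $c$ denotes positive constants, not always the same, which depend only on $k$, $n$ and $E$.
Constants implied by $\ll_d$, $\asymp_d$ and $O_d$ may also depend on $d$.
None of them depends on $C$.

Let $C$ be a curve of degree $e \leq E$, and let $y$, $F$, $f$, $g$ be as in Section 2.
Let $C_y \subseteq \PP^n_F$ be the geometrically integral curve corresponding to $y$, and let $\pi : \tC \to C_y$ be its normalization.
Put
\[
e_1 := e/f = \deg C_y, \qquad \nu := [F:\QQ] = \kappa f, \qquad \eta := \log H(C) \geq \log 2.
\]
The field $F$ has bounded degree and a primitive element of logarithmic height at most $c\eta$.
Therefore
\begin{equation}\label{eqdisc}
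\Delta_F \leq H(C)^c.
\end{equation}

The curve $C$ has at most $E^2$ singular geometric points, and each has at most $E$ branches.
So if $d > E^3$, the closed points of degree $d$ on $C$ and on $\tC$ correspond bijectively, and they are smooth points of $C$.
There are none unless $\iota(C)$ divides $d$, so we assume from now on that it does.
Put
\[
\delta := d/f, \qquad r := \delta - g, \qquad a := a_d(C) = \frac{r+1}{e_1}.
\]
Since $\delta \geq d/E$ and $g \leq E^2$, we may take $\delta$, $r$ and $a$ as large as we like by increasing $d_1$.
In particular we assume that $\delta \geq 3g+1$.

For an effective divisor $D$ on $\tC$, written as $P_1 + \dots + P_\delta$ with $P_i \in \tC(\overline{F})$, let
\[
M(D) := \prod_{i=1}^{\delta} H(\pi P_i)^{\nu} \geq 1.
\]
If $D$ is a closed point $x$ of degree $d$ over $k$, then $M(D) = M(x)$.
By a \emph{class} we mean a nonempty set $\fc$ consisting of all the effective $F$-rational divisors in a linear equivalence class of degree $\delta$ over $F$.
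Since $\iota(C)$ divides $d$, the Riemann--Roch theorem shows that classes exist.
Let
\[
m(\fc) := \min_{D \in \fc} M(D), \qquad N(\fc,B) := \#\{D \in \fc : D \ \text{is a closed point}, \ M(D) \leq B\}.
\]
Then
\begin{equation}\label{eqsumclasses}
N_d(C,B) = \sum_{\fc} N(\fc,B).
\end{equation}

\subsection{Estimates in families}

The following standard fact will be used repeatedly.
Products of varieties are given their Segre embeddings.

\begin{lemma}\label{lemmachine}
Let $\phi : Z \to Z'$ be a morphism of varieties.
Then $h(\phi(z)) \ll_\phi 1 + h(z)$ for $z \in Z(\overline{k})$.
If $\phi$ has finite fibres, then also $h(z) \ll_\phi 1 + h(\phi(z))$.
\end{lemma}
\begin{proof}
By Noetherian induction it is enough to treat a dense open subset of an irreducible $Z$.
On such a subset $\phi$ is given by forms of equal degree, which gives the first bound.
If the fibres are finite, each affine coordinate on $Z$ is algebraic over the function field of the image.
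On a smaller open set it is therefore a root of a nonzero polynomial whose coefficients are fixed polynomials in the affine coordinates of $\phi(z)$.
This gives the second bound.
\end{proof}

\begin{lemma}\label{lemmanypoints}
There is a $\gamma > 0$, depending only on $k$, $n$ and $E$, with the following property.
If the image under $\pi$ of an effective divisor $D$ contains at least $q$ distinct points of $\PP^n(\overline{F})$, then
\[
M(D) \geq \exp(-q)\, H(C)^{\gamma q - 1}.
\]
\end{lemma}
\begin{proof}
Let $l := E^2+1$.
Consider the variety of tuples $(y',Q_1,\dots,Q_l)$, where $y' \in Y$ and the $Q_i$ are distinct points of the curve $C_{y'}$.
Two distinct integral curves of degree at most $E$ share at most $E^2$ points, so the projection of this variety to $(\PP^n)^l$ is injective on geometric points.
By Lemma~\ref{lemmachine} there is a $c \geq 1$ such that $\sum_i h(Q_i) \geq \eta/c - 1$ for any $l$ distinct points of $C_y$.
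Applying this to $\lfloor q/l \rfloor$ disjoint sets of $l$ points, we get
\[
\log M(D) \geq \Big(\frac{q}{l} - 1\Big)\frac{\eta}{c} - q.
\]
So we may take $\gamma = 1/(lc)$.
\end{proof}

In characteristic zero, the normalization of the generic fibre of a family of curves is smooth.
By spreading out and Noetherian induction, we can partition $Y$ into finitely many smooth irreducible affine strata $Y'$ with the following property.
Over $Y'$ there are a smooth projective family $\mathcal{C} \to Y'$ and a finite $Y'$-morphism $\mathcal{C} \to \PP^n \times Y'$ which on each fibre is the normalization of the corresponding curve.
The relative Jacobian $\mathcal{J} \to Y'$ is a projective abelian scheme.
We fix an embedding $\mathcal{J} \subseteq \PP^N \times Y'$ by a line bundle which is symmetric on the fibres.
None of these choices involves $d$.

\begin{lemma}\label{lemclasses}
For $T \geq 1$, the number of classes $\fc$ with $m(\fc) \leq T$ is at most $T^c H(C)^{c\delta}$.
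\end{lemma}
\begin{proof}
Let $J = \mathcal{J}_y$ be the Jacobian of $\tC$ over $F$, and let $\hat{h}$ be the N\'eron--Tate height attached to its embedding in $\PP^N$.
The theorem of Silverman and Tate (\cite[Theorem A]{Sil83}; see also~\cite[Appendix A]{DGH21}) states that, uniformly in the family,
\begin{equation}\label{eqsilvermantate}
|\hat{h}(Q) - h(Q)| \leq c\eta \quad \text{for all} \ Q \in J(\overline{F}).
\end{equation}
The number of points of $\PP^N$ of bounded degree and height at most $T'$ is bounded by a polynomial in $T'$.
Hence
\begin{equation}\label{eqsmallpoints}
\#\{Q \in J(F) : \hat{h}(Q) \leq \eta\} \leq H(C)^c.
\end{equation}

Next we bound the rank of $J(F)$.
The abelian scheme $\mathcal{J}$ is defined over a finitely generated subring $\ZZ[z_1,\dots,z_l]$ of the coordinate ring of $Y'$.
The numbers $z_i(y)$ have a common denominator $\Delta \leq H(C)^c$, and $J$ has good reduction at the primes not dividing $\Delta$.
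The field $F_2 := F(J[2])$ has bounded degree and is unramified outside $2\Delta\Delta_F$.
By~\eqref{eqdisc}, its discriminant is at most $H(C)^c$, and therefore so is its class number.
Let $S$ be the set of primes of $F_2$ dividing $2\Delta$, and let $\Gamma$ be the group of square classes in $F_2^\times$ with even valuation at every prime outside $S$.
Then
\[
\#\Gamma \leq 2^{\#S + [F_2:\QQ]} \cdot \#\mathrm{Cl}(F_2) \leq H(C)^c.
\]
As in the proof of the weak Mordell--Weil theorem, $J(F_2)/2J(F_2)$ embeds in $\Gamma^{2g}$, and the kernel of $J(F)/2J(F) \to J(F_2)/2J(F_2)$ embeds in $H^1(\mathrm{Gal}(F_2/F),J[2])$, which has bounded order.
So $J(F)$ has rank at most $c\eta$.
Its torsion subgroup needs at most $2g$ generators.
Thus
\begin{equation}\label{eqcosets}
\#\big(J(F)/qJ(F)\big) \leq q^{c\eta} \quad \text{for every integer} \ q \geq 1.
\end{equation}

Given $\tau > 0$, take $q = \lceil 2\sqrt{\tau/\eta}\, \rceil$, so that $\log q \leq 2\sqrt{\tau/\eta}$.
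If two points of $J(F)$ with $\hat{h} \leq \tau$ are congruent modulo $qJ(F)$, their difference is $qQ$ with $Q \in J(F)$ and $\hat{h}(Q) \leq 4\tau/q^2 \leq \eta$.
So~\eqref{eqsmallpoints} and~\eqref{eqcosets} give
\begin{equation}\label{eqball}
\#\{Q \in J(F) : \hat{h}(Q) \leq \tau\} \leq H(C)^c \exp(c\sqrt{\tau\eta}).
\end{equation}

Finally, consider the morphism $j : \mathcal{C} \to \mathcal{J}$ which sends $P$ to the class of $\cO(e_1P) \otimes \pi^*\cO(-1)$.
By Lemma~\ref{lemmachine} and~\eqref{eqsilvermantate}, we have $\hat{h}(j(P)) \leq c(h(\pi P) + \eta)$.
Let $D = P_1 + \dots + P_\delta$ be $F$-rational with $M(D) \leq T$.
The point $j(D) := \sum_i j(P_i)$ lies in $J(F)$, and by the Cauchy--Schwarz inequality
\[
\hat{h}(j(D)) \leq \delta \sum_i \hat{h}(j(P_i)) \leq c(\delta \log T + \delta^2\eta) =: \tau.
\]
Here $\sqrt{\tau\eta} \leq c(\log T + \delta\eta)$.
If $j(D) = j(D')$, then $D - D'$ is $e_1$-torsion in the Picard group, so at most $e_1^{2g}$ classes give the same point $j(D)$.
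The lemma now follows from~\eqref{eqball}.
\end{proof}

\subsection{The height on a linear system}

For $D = P_1 + \dots + P_\delta$, choose homogeneous coordinates $p_i$ for $\pi P_i$.
The \emph{Chow form} of $D$ is
\[
\Ch_D(\ell) := \prod_{i=1}^{\delta} \ell(p_i).
\]
It is a form of degree $\delta$ in the coefficients of a linear form $\ell$, and it is defined up to a scalar.
By the lemmas of Gauss and Gelfond~\cite[\S1.6]{BG06}, for $F$-rational $D$ we have
\begin{equation}\label{eqgelfond}
M(D) \asymp_d H_F(\Ch_D).
\end{equation}
Here and below, the height of a form, or of a tuple of forms, is the projective height of the vector of all its coefficients.

Fix a class $\fc$ and a divisor $D_0 \in \fc$ with $M(D_0) = m(\fc)$.
The Riemann--Roch space $L(D_0)$ has dimension $r+1$ over $F$.
Given a basis $\varphi_0,\dots,\varphi_r$ and a nonzero $x \in \overline{F}^{\,r+1}$, write
\[
\varphi_x := \sum_i x_i\varphi_i, \qquad D_x := D_0 + \dv \varphi_x.
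\]
The map $x \mapsto D_x$ induces a bijection from $\PP^r(F)$ to $\fc$.

\begin{lemma}\label{lemchow}
There are a basis of $L(D_0)$ and a tuple $\Phi$ of $O_d(1)$ nonzero forms of degree $e_1$ in $F[x_0,\dots,x_r]$ with the following properties.
\begin{enumerate}
\item Each form is a product of linear forms over $\overline{F}$, and the forms have no common zero in $\PP^r(\overline{F})$.
\item There is a form $\Psi(x)$ in $\ell$, whose coefficients are fixed rational linear combinations of the entries of $\Phi(x)$, which is a Chow form of $D_x$ for every $x \neq 0$.
\item $M(D_x) \asymp_d H_F(\Phi(x))$ for $x \in \PP^r(F)$.
\item $h(\Phi) \ll_d \eta + \log m(\fc)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\Ch_{D_0}$ with coefficients in $F$.
Let $\mathcal{L}$ be the set of linear forms $\ell$ with coefficients in $\{0,1,\dots,2\delta\}$ such that $\Ch_{D_0}(\ell) \neq 0$.
If a form $G$ of degree $\delta$ vanishes on $\mathcal{L}$, then $G \cdot \Ch_{D_0}$ vanishes on all of $\{0,\dots,2\delta\}^{n+1}$, and so $G = 0$.
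Thus evaluation on $\mathcal{L}$ is an injective linear map on forms of degree $\delta$.
It is defined over $\QQ$, and for given $d$ it belongs to a finite list.

For $\ell \in \mathcal{L}$, the divisor $\dv \ell$ of the section $\pi^*\ell$ has degree $e_1$ and is disjoint from $D_0$.
Define
\[
\Phi_\ell(x) := \Ch_{D_0}(\ell) \prod_{Q \in \dv \ell} \varphi_x(Q),
\]
where the geometric points $Q$ are taken with multiplicity.
This is a product of $e_1$ nonzero linear forms in $x$, and it has coefficients in $F$.

Let $x \neq 0$.
Each of $\Phi_\ell(x)$ and $\Ch_{D_x}(\ell)$ vanishes exactly when $\dv \ell$ meets $D_x$.
If neither $\dv \ell$ nor $\dv \ell'$ meets $D_x$, then Weil reciprocity for the functions $\varphi_x$ and $\ell/\ell'$ gives
\[
\frac{\Ch_{D_x}(\ell)}{\Ch_{D_x}(\ell')} = \frac{\Phi_\ell(x)}{\Phi_{\ell'}(x)}.
\]
So $\Phi(x) := (\Phi_\ell(x))_{\ell \in \mathcal{L}}$ is a nonzero multiple of the nonzero vector $(\Ch_{D_x}(\ell))_{\ell \in \mathcal{L}}$.
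This proves (1).
Applying a left inverse of the evaluation map gives (2), and~\eqref{eqgelfond} then gives (3).

So far the basis was arbitrary, and we now choose it.
The pair $(y,D_0)$ is an $F$-point of the relative symmetric power $Z = \mathrm{Sym}^\delta(\mathcal{C}/Y')$.
By Lemma~\ref{lemmachine}, its logarithmic height is $\ll_d \eta + \log m(\fc)$.
Since $\delta > 2g-2$, the spaces $L(D)$ are the fibres of a vector bundle on $Z$.
Partition $Z$ into finitely many locally closed pieces on each of which this bundle has a basis, the set $\mathcal{L}$ is constant, and the Chow form can be written with regular coefficients.
On such a piece, $\dv \ell$ is finite and flat over the base and is disjoint from the universal divisor.
The product in the definition of $\Phi_\ell$ is the norm of $\varphi_x$ from $\dv \ell$ to the base.
In the chosen basis, the coefficients of $\Phi$ are therefore regular functions on the piece.
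Now (4) follows from Lemma~\ref{lemmachine}.
\end{proof}

\subsection{A covering lemma}

We have no control on how the constant in Lemma~\ref{lemchow}(4) depends on $d$.
So we need to count points in such a way that $H(\Phi)$ enters only to an arbitrarily small power.

\begin{lemma}\label{lemcover}
Let $F$ be a number field of degree $\nu$.
Let $\Phi = (\Phi_1,\dots,\Phi_l)$ be a tuple of nonzero forms of degree $e_1$ in $F[x_0,\dots,x_r]$ which satisfies Lemma~\ref{lemchow}(1).
Put $R := 2\Delta_F H(\Phi)$, and let $B \geq 1$ and $\varepsilon > 0$.
Then there are $O_{\nu,r,e_1,l,\varepsilon}(\Delta_F R^\varepsilon)$ pairs $(\Lambda,\|\cdot\|)$, each consisting of a subgroup $\Lambda$ of finite index in $\cO_F^{r+1}$ and a norm on $F^{r+1} \otimes_\QQ \RR$, with the following properties.
\begin{enumerate}
\item Every $x \in \PP^r(F)$ with $B/2 < H_F(\Phi(x)) \leq B$ has, for one of the pairs, a representative in $\Lambda$ of norm at most $1$.
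\item For every pair and every nonzero $z \in \Lambda$, we have $H_F(\Phi(z)) \leq B\,(2\|z\|)^{\nu e_1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $b$ denotes positive constants depending only on $\nu$, $r$, $e_1$ and $l$.
Scale $\Phi$ so that one of its coefficients is $1$.
We can factor $\Phi_j = \prod_{i=1}^{e_1} L_{ij}$ over an extension $F'/F$ of degree at most $b$.
By Gelfond's lemma we can do so with linear forms $L_{ij}$ whose coefficients have height at most $R^b$.
Multiplying all the $L_{ij}$ by a common denominator only rescales $\Phi$.
So we may assume that their coefficients are algebraic integers, all of whose conjugates have absolute value at most $R^b$.

Let $t := (r+1)e_1$.
Since the $\Phi_j$ have no common zero, $r+1$ general linear combinations of them form a regular sequence.
So the ideal they generate contains every form of degree $t$.
Solving the resulting linear equations by Cramer's rule, we find a positive integer $A \leq R^b$ and identities
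\begin{equation}\label{eqnull}
A x_i^t = \sum_j G_{ij}(x)\Phi_j(x) \qquad (0 \leq i \leq r).
\end{equation}
Here the $G_{ij}$ are forms over $\cO_F$, and all conjugates of their coefficients have absolute value at most $R^b$.

Let $\sigma$ run over the $\nu$ embeddings of $F$ in $\CC$, and fix an extension of each to $F'$.
Write $|x|_\sigma := \max_i |\sigma x_i|$.
Consider a point as in (1).
Apply Minkowski's theorem to the inverse of the fractional ideal generated by its coordinates.
This gives a representative $x \in \cO_F^{r+1}$ with $|x|_\sigma \leq \Delta_F^{1/(2\nu)} H(x)$ for all $\sigma$.
Let $\fa$ be the ideal generated by the $x_i$.
Since $\prod_\sigma |x|_\sigma = H(x)^\nu\, \mathrm{N}\fa$, we obtain
\[
\mathrm{N}\fa \leq \Delta_F^{1/2} \quad \text{and} \quad |x|_\sigma \geq \Delta_F^{-1/2} H(x) \ \text{for all} \ \sigma.
\]
Let $\fg$ be the ideal generated by the $\Phi_j(x)$, so that
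\begin{equation}\label{eqheightphi}
H_F(\Phi(x)) = (\mathrm{N}\fg)^{-1} \prod_\sigma \max_j |\sigma\Phi_j(x)|.
\end{equation}
By~\eqref{eqnull} we have $A\fa^t \subseteq \fg$, and so $1 \leq \mathrm{N}\fg \leq R^b$.
By~\eqref{eqnull} again, $\max_j |\sigma\Phi_j(x)|$ lies between $R^{-b}|x|_\sigma^{e_1}$ and $R^b|x|_\sigma^{e_1}$.
Put $U := B^{1/(\nu e_1)}$.
It follows from~\eqref{eqheightphi} that $H(x)$, and with it every $|x|_\sigma$, lies between $R^{-b}U$ and $R^bU$.
Thus there is a constant $b_1 > 0$, depending only on $\nu$, $r$, $e_1$ and $l$, such that
\begin{equation}\label{eqsizes}
|\sigma L_{ij}(x)| \leq R^{b_1}U \quad \text{and} \quad \max_j |\sigma\Phi_j(x)| \geq R^{-b_1}U^{e_1}.
\end{equation}

We define the \emph{type} of $x$ to consist of the ideal $\fa$, the ideals
\[
\fb_{ij} := L_{ij}(x)\cO_{F'} + A\fa^t\cO_{F'},
\]
and the numbers $\beta_{ij\sigma}$, where $\beta_{ij\sigma}$ is the least element of $2^{\ZZ}$ which is at least
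\[
\max\big(|\sigma L_{ij}(x)|, \ R^{-e_1b_1}U\big).
\]
There are $O(\Delta_F)$ choices for $\fa$.
Each $\fb_{ij}$ divides $A\fa^t\cO_{F'}$, an ideal of norm at most $R^b$ in a field of bounded degree.
By~\eqref{eqsizes}, each $\beta_{ij\sigma}$ takes $O(\log R)$ values.
The divisor bound now shows that there are $O(\Delta_F R^\varepsilon)$ types.

To each type which occurs we attach the pair
\[
\Lambda := \{z \in \cO_F^{r+1} : L_{ij}(z) \in \fb_{ij} \ \text{for all} \ i,j\}, \qquad \|z\| := \max_{i,j,\sigma} \frac{|\sigma L_{ij}(z)|}{\beta_{ij\sigma}}.
\]
The second formula defines a norm because the $L_{ij}$ have no common nontrivial zero.
Property (1) holds by construction.

To prove (2), fix an $x$ of the given type.
We claim that for all $j$ and $\sigma$,
\begin{equation}\label{eqbeta}
\prod_i \beta_{ij\sigma} \leq 2^{e_1} \max_{j'} |\sigma\Phi_{j'}(x)|.
\end{equation}
If $|\sigma L_{ij}(x)| \geq R^{-e_1b_1}U$ for every $i$, then the product is at most $2^{e_1}|\sigma\Phi_j(x)|$.
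Otherwise it is at most
\[
2^{e_1} R^{-e_1b_1} R^{(e_1-1)b_1} U^{e_1} = 2^{e_1} R^{-b_1} U^{e_1},
\]
and~\eqref{eqbeta} follows from~\eqref{eqsizes}.

Now let $z \in \Lambda$ be nonzero.
For each $j$,
\[
\Phi_j(z) \in \prod_i \fb_{ij} \subseteq \Phi_j(x)\cO_{F'} + A\fa^t\cO_{F'} \subseteq \fg\cO_{F'}.
\]
Since $\Phi_j(z) \in F$, this means that $\Phi_j(z) \in \fg$.
Using~\eqref{eqbeta} and~\eqref{eqheightphi}, we conclude that
\[
H_F(\Phi(z)) \leq (\mathrm{N}\fg)^{-1} \prod_\sigma \max_j |\sigma\Phi_j(z)| \leq (2\|z\|)^{\nu e_1} H_F(\Phi(x)) \leq B\,(2\|z\|)^{\nu e_1}. \qedhere
\]
\end{proof}

\subsection{Counting in one class}

\begin{proposition}\label{propupper}
For $d \geq d_1$, every class $\fc$ and all $B \geq 1$,
\[
N(\fc,B) \ll_d H(C)^{c - \gamma\delta a/16}\, m(\fc)^{1-a/4}\, B^a.
\]
\end{proposition}
\begin{proof}
Write $m := m(\fc)$ and $W := \max(m, H(C)^{\gamma\delta/4})$.
We may assume that $\gamma\delta/3 - 1 \geq \gamma\delta/4$.
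By Lemma~\ref{lemmanypoints} and the definition of $m$,
\begin{equation}\label{eqW}
M(D) \gg_d W \quad \text{if $D \in \fc$ and $\pi(D)$ has at least $\delta/3$ distinct points.}
\end{equation}

Take $\Phi$ from Lemma~\ref{lemchow}.
By part (3) of that lemma and a dyadic decomposition, it is enough to bound the number of $x \in \PP^r(F)$ such that $D_x$ is a closed point and $B/2 < H_F(\Phi(x)) \leq B$.
We may assume that there is such an $x$.
Then $\pi(D_x)$ has $\delta$ distinct points, so $W \ll_d B$ by~\eqref{eqW}.

We apply Lemma~\ref{lemcover}.
By~\eqref{eqdisc} and Lemma~\ref{lemchow}(4), we can choose $\varepsilon$ in terms of $k$, $n$, $E$ and $d$ so that $R^\varepsilon \leq H(C)m$.
The number of pairs is then $\ll_d H(C)^c m$.

Fix a pair $(\Lambda,\|\cdot\|)$.
Let $\rho := \nu(r+1)$ be the rank of $\Lambda$, and let $\lambda_1 \leq \dots \leq \lambda_\rho$ be its successive minima.
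Heights are at least $1$, so Lemma~\ref{lemcover}(2) gives
\begin{equation}\label{eqfirstminima}
\lambda_j^{\nu e_1} \gg_d 1/B \quad \text{for all} \ j.
\end{equation}
We claim that, in addition,
\begin{equation}\label{eqlastminima}
\lambda_j^{\nu e_1} \gg_d W/B \quad \text{for} \ j > \rho/2.
\end{equation}

Let $j > \rho/2$, and let $z_1,\dots,z_j \in \Lambda$ be linearly independent over $\QQ$, of norm at most $\lambda_j$.
Their span over $F$ has dimension greater than $q := \lfloor (r+1)/2 \rfloor$, and $q \geq (\delta-g)/2 \geq \delta/3$.
Choose $q$ geometric points of $\tC$ outside $D_0$ with distinct images under $\pi$.
There is a nonzero $z$ in the $\overline{F}$-span of the $z_i$ such that $\varphi_z$ vanishes at all of them.
For this $z$, the form $\Psi(z)$ has at least $q$ pairwise non-proportional linear factors.

Let $\Sigma$ consist of $0$ and of those products of $\delta$ linear forms which have fewer than $q$ pairwise non-proportional factors.
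It is the cone over a finite union of images of products of projective spaces.
So it is Zariski closed, and it is defined by polynomials of degree $O_d(1)$.
By the previous paragraph, for one of these polynomials $G$, the polynomial
\[
(u_1,\dots,u_j) \mapsto G\big(\Psi(u_1z_1 + \dots + u_jz_j)\big)
\]
is not identically zero.
It has degree $O_d(1)$, so it is nonzero at some integer point with coordinates $O_d(1)$.
This gives a nonzero $z \in \Lambda$ with $\|z\| \ll_d \lambda_j$ such that $\pi(D_z)$ has at least $q$ distinct points.
By~\eqref{eqW} and Lemma~\ref{lemcover}(2),
\[
W \ll_d M(D_z) \ll_d H_F(\Phi(z)) \ll_d B\lambda_j^{\nu e_1},
\]
which proves~\eqref{eqlastminima}.

The number of points of $\Lambda$ in the unit ball is $\ll_\rho \prod_j \max(1,\lambda_j^{-1})$; see~\cite{Hen02}.
Recall that $1 \leq W \ll_d B$ and $\rho/(\nu e_1) = a$.
By~\eqref{eqfirstminima} and~\eqref{eqlastminima}, this number is
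\[
\ll_d B^a W^{-a/2} \leq B^a\, m^{-a/4} H(C)^{-\gamma\delta a/16}.
\]
Multiplying by the number of pairs completes the proof.
\end{proof}

For the asymptotic count in one class we quote two facts about $\PP^r(F)$.
\begin{enumerate}
\item[(a)] Let $S$ be a finite set of places of $F$.
As $T \to \infty$, the points $x \in \PP^r(F)$ with $H_F(x) \leq T$ become equidistributed in $\prod_{v \in S} \PP^r(F_v)$ with respect to a probability measure $\omega$.
See Peyre~\cite[\S3 and \S6]{Pey95}.
\item[(b)] Let $I \to \PP^r_F$ be a finite surjective morphism with $I$ integral.
The points $x \in \PP^r(F)$ whose fibre is not integral form a thin set, and a thin set contains $o(T^{r+1})$ points with $H_F(x) \leq T$.
See~\cite[\S9.2 and \S13.1]{Ser97}.
\end{enumerate}

\begin{proposition}\label{propasymp}
For every class $\fc$ there is a constant $c(\fc) > 0$ such that $N(\fc,B) \sim c(\fc)B^a$ as $B \to \infty$.
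\end{proposition}
\begin{proof}
Let $v$ be a place of $F$.
Let $|\cdot|_v$ be the absolute value which extends the usual real or $p$-adic one, and let $n_v$ be the local degree.
For vectors and forms, $|\cdot|_v$ denotes the maximum over the entries or coefficients.
For a product of linear forms $G(\ell) = \prod_i \ell(p_i)$ put $|G|_v^* := \prod_i |p_i|_v$.

If $v$ is finite, then $|G|_v^* = |G|_v$ by Gauss's lemma.
If $v$ is infinite, then $|G|_v^*/|G|_v$ is a positive continuous function on the projective variety of such products.
Indeed, it pulls back to a continuous function on the compact space $\PP^n(\CC)^\delta$, of which that variety is a quotient.
By Lemma~\ref{lemchow}(2), it follows that
\[
\psi_v(x) := \big(|\Psi(x)|_v^* \big/ |x|_v^{e_1}\big)^{n_v}
\]
is positive and continuous on $\PP^r(F_v)$.
The coefficients of $\Psi$ have no common zero, so by the Nullstellensatz $\psi_v = 1$ for all $v$ outside a finite set $S$.
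Writing $\psi := \prod_{v \in S} \psi_v$, we have exactly
\[
M(D_x) = \psi(x) H_F(x)^{e_1} \quad \text{for} \ x \in \PP^r(F).
\]

Partition $\prod_{v \in S} \PP^r(F_v)$ into finitely many sets with $\omega$-null boundary on which $\psi$ is nearly constant.
Theorem~\ref{thmschanuel} and (a) then give
\[
\#\{x \in \PP^r(F) : M(D_x) \leq B\} \sim c(F,r)\, B^a \int \psi^{-a}\, \mathrm{d}\omega.
\]

It remains to discard those $x$ for which $D_x$ is not a closed point.
Since $\delta \geq 2g$, the linear system has no base points.
So the universal divisor $I \subseteq \PP^r \times \tC$ is a $\PP^{r-1}$-bundle over $\tC$, and in particular it is integral.
It is finite over $\PP^r$, with fibre $D_x$ over $x$.
Since $\psi$ is bounded below, (b) shows that we discard only $o(B^a)$ points.
\end{proof}

We can now finish the proof of Theorem~\ref{thmon}.
If $d_1$ is large enough, then $a/4$ exceeds the constant $c$ of Lemma~\ref{lemclasses} by at least $2$.
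Splitting the values of $m(\fc)$ into dyadic ranges, we get
\[
\sum_{\fc} m(\fc)^{1-a/4} \ll H(C)^{c\delta}.
\]
By~\eqref{eqsumclasses} and Proposition~\ref{propupper},
\[
N_d(C,B) \ll_d H(C)^{\delta(c - \gamma a/16)} B^a.
\]
Neither $c$ nor $\gamma$ depends on $d$.
For large $d$ we have $\delta \geq d/E$, $a \geq d/(2E)$ and $c \leq \gamma a/32$.
So part (1) holds with $\theta = \gamma/(64E^2)$.

The same bounds allow us to divide~\eqref{eqsumclasses} by $B^a$ and pass to the limit term by term.
By Proposition~\ref{propasymp} we get $c_d(C) = \sum_{\fc} c(\fc)$.
This sum is finite, and it is positive because there is at least one class.
This proves part (2).

\section{Proof of Theorem~\ref{thmmain} and Corollary~\ref{corexamples}}

We first show that finitely many curves account for all the large degrees which occur on $X$.

\begin{lemma}\label{lemindex}
There is a finite set $\mathcal{F}$ of curves of $X$ such that, for all but finitely many closed points $x \in X$, the degree of $x$ is divisible by $\iota(C)$ for some $C \in \mathcal{F}$.
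\end{lemma}
\begin{proof}
Partition $X$ into finitely many smooth integral locally closed subvarieties $U$, and discard those of dimension zero.
For each remaining $U$, choose a finite set $Z$ of closed points of $U$ whose degrees have the same greatest common divisor as the degrees of all closed points of $U$.
It is enough to find a curve $C$ of $U$ which contains $Z$ in its smooth locus.
For then $\iota(C)$ divides the degree of every closed point of $U$.

If $\dim U = 1$, take the closure of $U$.
Suppose that $\dim U \geq 2$.
The forms of a sufficiently large degree which vanish on $Z$ span the cotangent spaces at the points of $Z$ and define an immersion of $U \smallsetminus Z$.
By Bertini's theorems, a general such form cuts out a smooth subvariety $U' \supseteq Z$ of codimension one which meets each geometric component of $U$ in an irreducible variety.
Since $k$ is infinite, we can take the form to be defined over $k$.
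The geometric components of $U'$ are then conjugate, so $U'$ is integral.
Repeating this step, we arrive at the required curve.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmmain}}

We may assume that $\dim X \geq 1$.
Let $e_0$ be the largest degree of a curve in $\mathcal{F}$, and put
\[
E := 8\kappa e_0.
\]
Let $d$ be large, and suppose that $X$ has a closed point of degree $d$.
By Lemma~\ref{lemindex}, $d$-admissible curves exist and their least degree $e$ is at most $e_0$.
Since $\iota(C)$ divides $\deg C$, the set of $d$-admissible curves of degree at most $e_0$ depends only on $d$ modulo $e_0!$.
The same is therefore true of $(e,\chi)$.

Put $a := (d+\chi)/e$.
By~\eqref{eqabounds}, we have $a \geq d/e_0 - e_0$.
Also by~\eqref{eqabounds}, if $d$ is large in terms of $E$, then every $d$-admissible curve $C$ of degree at most $E$ has $a_d(C) \leq a$, with equality exactly when $\deg C = e$ and $\chi(C) = \chi$.
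The exponent in Theorem~\ref{thmoff} is
\[
\beta = \frac{d}{2e_0} + O(\sqrt{d}),
\]
which is less than $a$ for large $d$.

Write $X = \overline{X} \smallsetminus X'$, where $\overline{X}$ and $X'$ are closed and are defined by forms of degree at most $b$.
We assume that $d > \max(bE,E^2)$.
Let $C$ be a curve of degree at most $E$.
If $C$ is not a curve of $X$, then by B\'ezout's theorem $C \cap X$ has at most $bE$ geometric points, so it contains no closed point of degree $d$.
If $C$ is a curve of $X$, then the same is true of $C \cap X'$, so every closed point of degree $d$ on $C$ lies in $X$.
Two distinct curves of degree at most $E$ share at most $E^2$ geometric points, and hence no closed point of degree $d$.
So Theorem~\ref{thmoff} gives
\begin{equation}\label{eqdecomp}
N_d(X,B) = \sum_C N_d(C,B) + O(B^{\beta}),
\end{equation}
where $C$ runs over the curves of $X$ of degree at most $E$.
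By Theorem~\ref{thmon}(2), only $d$-admissible curves contribute.

For these curves, Theorem~\ref{thmon}(1) gives
\[
B^{-a} N_d(C,B) \ll H(C)^{-\theta d^2}
\]
uniformly in $C$ and in $B \geq 1$.
Distinct curves correspond to distinct closed points of $Y$ of degree at most $E$.
The number of these with $H(C) \leq T$ is bounded by a power of $T$ which does not depend on $d$.
Hence $\sum_C H(C)^{-\theta d^2}$ converges for large $d$.
We may therefore divide~\eqref{eqdecomp} by $B^a$ and apply dominated convergence.
By Theorem~\ref{thmon}(2),
\[
\lim_{B \to \infty} B^{-a} N_d(X,B) = \sum_{\substack{C \ d\text{-admissible} \\ \deg C = e, \ \chi(C) = \chi}} c_d(C).
\]
The sum is finite and nonempty, and its terms are positive.
The same argument shows that all the other curves together contribute $o(B^a)$. \qed

\subsection*{Proof of Corollary~\ref{corexamples}}

A curve of degree one is a line defined over $k$, and it has $\chi = \iota = 1$.
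In case (1), $X$ has closed points of every degree and $(e,\chi) = (1,1)$.

In case (2), let $C_0$ be the image of the given curve under an Abel--Jacobi map defined over $k$.
It has $\deg C_0 = mg$, $\chi(C_0) = 1-g$ and $\iota(C_0) = 1$.
By Theorem~\ref{thmon}(2) it has closed points of every large degree.
Since $X$ is geometrically simple, every integral curve in $X_{\overline{k}}$ generates $X_{\overline{k}}$.
By the theorem of Matsusaka and Ran (see~\cite{Deb94}), such a curve has intersection number at least $g$ with $\Theta$, and equality forces it to be smooth of genus $g$.
So every curve of $X$ has degree at least $mg$, and those of degree $mg$ are geometrically integral and have $\chi = 1-g$.
Thus $(e,\chi) = (mg,1-g)$.

In both cases the result follows from Theorem~\ref{thmmain} and the identity $Z_d(X,T) = d\, N_d(X,T^{\kappa d})$. \qed

\subsection*{Remark}

Theorems~\ref{thmoff} and~\ref{thmon} also count the points which remain when the dominant curves are removed.
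For example, take $X = \PP^n$ with $n \geq 2$ and $E = 16\kappa$, and omit the lines from~\eqref{eqdecomp}.
A curve of degree two is either a smooth conic, with $\chi = 1$, or a pair of conjugate lines, with $\chi = \iota = 2$.
So for large $d$, the argument above shows that the number of closed points of degree $d$ with $M(x) \leq B$ which lie on no line defined over $k$ is asymptotic to a positive multiple of
\[
B^{(d+2)/2} \ \text{if $d$ is even}, \qquad B^{(d+1)/2} \ \text{if $d$ is odd}.
\]

Some lower bound on $d$ is needed in Theorem~\ref{thmmain}, since by Theorem~\ref{thmschmidt} its conclusion fails for $\PP^n$ when $d < n$.
We have not made $d_0$ explicit.

\begin{thebibliography}{DGH21}

\bibitem[BG06]{BG06}
E.~Bombieri and W.~Gubler.
\newblock {\em Heights in Diophantine Geometry}.
\newblock Cambridge University Press, 2006.

\bibitem[BM90]{BM90}
V.~V. Batyrev and Yu.~I. Manin.
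\newblock Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques.
\newblock {\em Math. Ann.}, 286:27--43, 1990.

\bibitem[BS87]{BS87}
E.~Bombieri and W.~M. Schmidt.
\newblock On Thue's equation.
\newblock {\em Invent. Math.}, 88:69--81, 1987.

\bibitem[Cou20]{Cou20}
J.-M. Couveignes.
\newblock Enumerating number fields.
\newblock {\em Ann. of Math.}, 192:487--497, 2020.

\bibitem[Deb94]{Deb94}
O.~Debarre.
\newblock Degrees of curves in abelian varieties.
\newblock {\em Bull. Soc. Math. France}, 122:343--361, 1994.

\bibitem[DGH21]{DGH21}
V.~Dimitrov, Z.~Gao, and P.~Habegger.
\newblock Uniformity in Mordell--Lang for curves.
\newblock {\em Ann. of Math.}, 194:237--298, 2021.

\bibitem[Gao95]{Gao95}
X.~Gao.
\newblock On Northcott's theorem.
\newblock PhD thesis, University of Colorado, 1995.

\bibitem[Gui17]{Gui17}
Q.~Guignard.
\newblock Counting algebraic points of bounded height on projective spaces.
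\newblock {\em J. Number Theory}, 170:103--141, 2017.

\bibitem[Hen02]{Hen02}
M.~Henk.
\newblock Successive minima and lattice points.
\newblock {\em Rend. Circ. Mat. Palermo (2) Suppl.}, 70:377--384, 2002.

\bibitem[LeR14]{LeR14}
C.~Le~Rudulier.
\newblock Points alg\'ebriques de hauteur born\'ee.
\newblock PhD thesis, Universit\'e de Rennes 1, 2014.

\bibitem[MV07]{MV07}
D.~Masser and J.~D. Vaaler.
\newblock Counting algebraic numbers with large height II.
\newblock {\em Trans. Amer. Math. Soc.}, 359:427--445, 2007.

\bibitem[Nor49]{Nor49}
D.~G. Northcott.
\newblock An inequality in the theory of arithmetic on algebraic varieties.
\newblock {\em Proc. Cambridge Philos. Soc.}, 45:502--509, 1949.

\bibitem[OT89]{OT89}
T.~Ooe and J.~Top.
\newblock On the Mordell--Weil rank of an abelian variety over a number field.
\newblock {\em J. Pure Appl. Algebra}, 58:261--265, 1989.

\bibitem[Pey95]{Pey95}
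E.~Peyre.
\newblock Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano.
\newblock {\em Duke Math. J.}, 79:101--218, 1995.

\bibitem[Sch79]{Sch79}
S.~H. Schanuel.
\newblock Heights in number fields.
\newblock {\em Bull. Soc. Math. France}, 107:433--449, 1979.

\bibitem[Sch93]{Sch93}
W.~M. Schmidt.
\newblock Northcott's theorem on heights I. A general estimate.
\newblock {\em Monatsh. Math.}, 115:169--181, 1993.

\bibitem[Sch95]{Sch95}
W.~M. Schmidt.
\newblock Northcott's theorem on heights II. The quadratic case.
\newblock {\em Acta Arith.}, 70:343--375, 1995.

\bibitem[Ser97]{Ser97}
J.-P. Serre.
\newblock {\em Lectures on the Mordell--Weil Theorem}.
\newblock Vieweg, third edition, 1997.

\bibitem[Sil83]{Sil83}
J.~H. Silverman.
\newblock Heights and the specialization map for families of abelian varieties.
\newblock {\em J. Reine Angew. Math.}, 342:197--211, 1983.

\bibitem[Thu01]{Thu01}
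J.~L. Thunder.
\newblock Decomposable form inequalities.
\newblock {\em Ann. of Math.}, 153:767--804, 2001.

\bibitem[Wid09]{Wid09}
M.~Widmer.
\newblock Counting points of fixed degree and bounded height.
\newblock {\em Acta Arith.}, 140:145--168, 2009.

\end{thebibliography}

\end{document}
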